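\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{\bf Finite-time blow-up in chemorepulsion and Lotka--Volterra systems with repulsive advection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study reaction-advection-diffusion systems in which a population moves down the gradient of a signal or of a second species. Such repulsion is usually regarded as a mechanism against aggregation. We prove that it can cause blow-up in finite time. For the fully parabolic chemorepulsion system $u_t=\Delta u+\nabla\cdot(u\nabla v)$, $v_t=\Delta v-v+u$, we construct smooth positive solutions of arbitrarily small mass that blow up, in every smooth bounded domain of $\R^7$ and in every ball of $\R^N$, $N\geq7$. We obtain the same conclusion from dimension five on for a Lotka--Volterra system in which the prey evades its predator, even in the presence of logistic crowding. Both results hold for all positive diffusion and advection rates. The solutions are imploding waves, asymptotic to smooth self-similar solutions of the hyperbolic system obtained by dropping diffusion.

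\medskip
\textbf{Keywords: Finite-time blow-up, chemorepulsion, Lotka--Volterra system, predator-taxis, self-similar solution, saddle-node.}
\end{abstract}

\section{Introduction}
Many organisms move away from what harms them, be it a competitor, a predator or a chemical. A basic question about models of this behavior is whether their solutions stay bounded. We consider the system
\begin{equation}\label{sys}
\left\{
\begin{array}{ll}
u_t=\nabla\cdot(D_1\nabla u+\chi u\nabla v)+(a_1-b_1u-c_1v)u,&x\in\Omega,~t>0,\\
\tau v_t=D_2\Delta v+b_2uv^\alpha+(a_2-c_2v)v,&x\in\Omega,~t>0,\\
\frac{\partial u}{\partial\mathbf n}=\frac{\partial v}{\partial\mathbf n}=0,&x\in\partial\Omega,~t>0,\\
u(x,0)=u_0(x)>0,~v(x,0)=v_0(x)>0,&x\in\Omega,
\end{array}
\right.
\end{equation}
in a smooth bounded domain $\Omega\subset\R^N$. The constants $D_1,D_2,\chi,\tau,b_2$ are positive, $b_1,c_1,c_2$ are nonnegative, $a_1,a_2$ are real, and $\alpha\in\{0,1\}$. Because $\chi>0$, the population $u$ flees from $v$. If $\alpha=1$, the kinetics are of Lotka--Volterra type, $v$ is a predator, and $b_1$ is the crowding rate of its prey. If $\alpha=0$, then $v$ is a repellent secreted by $u$, and \eqref{sys} contains the chemorepulsion system
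\begin{equation}\label{rep}
u_t=\Delta u+\nabla\cdot(u\nabla v),\qquad v_t=\Delta v-v+u.
\end{equation}

In this paper we show that repulsion does not prevent blow-up. For $\alpha=0$ and $b_1=0$, and in particular for \eqref{rep}, there are smooth solutions that become unbounded in finite time whenever $N\geq7$; see Theorem \ref{thmA}. For $\alpha=1$ the same is true whenever $N\geq5$, for all but finitely many values of $\tau b_1/b_2$ in $[0,\frac14)$; see Theorem \ref{thmB}. No condition is placed on the remaining coefficients. In the lowest dimension, the domain and the blow-up point are arbitrary. In higher dimensions, the domain has a rotational symmetry and blow-up takes place on a sphere. We also determine the blow-up rates and profiles.

Our starting point is the work of Gai, Wang and Yan \cite{GWY} on a competition model with the same first equation. They placed their model in the family
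\begin{equation}\label{gen}
\begin{array}{l}
u_t=\nabla\cdot(D_1\nabla u+\chi\Phi_1(u,v)\nabla v)+f(u,v),\\
v_t=\nabla\cdot(D_2\nabla v+\chi\Phi_2(u,v)\nabla u)+g(u,v).
\end{array}
\end{equation}
They proved boundedness for it in one dimension and, under restrictions on the coefficients, for a parabolic-elliptic version in higher dimensions. Following a remark of Cosner \cite{C}, they asked whether advection down the gradient, $\chi>0$, is enough to exclude blow-up in \eqref{gen}. They also asked whether the crowding term is enough. System \eqref{sys} is of the form \eqref{gen} with $\Phi_1=u$ and $\Phi_2=0$, so neither effect suffices in this family. In fact, for $\alpha=1$ it is the model of \cite{GWY} with constant sensitivity and with the sign of $b_2$ reversed. Our results do not apply to the competitive sign, for which $v$ is bounded by the maximum principle.

The question has received most attention for \eqref{rep}. With the opposite sign of advection this is the Keller--Segel system, for which Winkler \cite{W13} proved finite-time blow-up in balls of dimension $N\geq3$. With the repulsive sign, the coercive functional $\int_\Omega(u\ln u+\frac12|\nabla v|^2)$ decreases in time. Cie\'slak, Lauren\c cot and Morales-Rodrigo used it to obtain the following result.

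\begin{theorem}[\cite{CLM}]
Consider the Neumann problem for \eqref{rep} in a smooth bounded convex domain, with smooth nonnegative initial data. If $N=2$, the solution is global, classical and bounded, and it converges to a constant steady state. If $N=3$ or $4$, there is a global weak solution.
\end{theorem}

Conditional regularity results for $N=3$ are given in \cite{CFHS}. Whether all classical solutions of \eqref{rep} are global for $N\geq3$ has remained open; see \cite{CFHS} and the recent account in \cite{LLM}. Theorem \ref{thmA} gives a negative answer for every $N\geq7$. In the other direction, sufficiently strong logistic damping yields boundedness in convex domains \cite{W10}. Global existence in all dimensions was also proved recently for attraction toward a consumed signal \cite{SWY}. For models with predator-taxis we refer to \cite{WWS}. We know of no earlier blow-up result for \eqref{sys} with $\chi>0$.

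The mechanism differs from chemotactic collapse. Without diffusion and decay, \eqref{rep} becomes the quasilinear wave equation $v_{tt}=\nabla\cdot(v_t\nabla v)$, which is hyperbolic precisely because the advection is repulsive. An incoming spherical wave can focus on a length scale $(T-t)^\beta$. If $\beta<\frac12$, this scale is much larger than the diffusion length, and diffusion is too slow to stop the wave.

This scenario was found by Merle, Rapha\"el, Rodnianski and Szeftel for compressible fluids \cite{MRRS} and for the defocusing Schr\"odinger equation \cite{MRRS2}; see also \cite{BCG,CGSS}. We follow their plan: construct a profile that is smooth across the sonic sphere, and then remove finitely many unstable modes by a topological argument. As in \cite{MRRS}, our profiles arise near a saddle-node of the profile equation. Kristiansen and Szmolyan \cite{KS} related this phenomenon to the divergence of the formal center manifold. We use the divergence through a known fact from complex dynamics: it forces the separatrix of the saddle to be ramified at the node \cite{G,R}. Raising the dimension by blowing up on a sphere is an idea used in \cite{Ra}. We prove all of these ingredients in the form needed here.

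The paper is arranged as follows. Section \ref{s2} treats planar vector fields near a saddle-node. Section \ref{s3} constructs the self-similar profiles, and Section \ref{s4} studies the linearization around them. Section \ref{s5} contains the two main theorems and their proofs. Section \ref{s6} discusses the results and some open problems.

Throughout, $\jy=(1+|y|^2)^{1/2}$. The letter $C$ stands for positive constants whose values are unimportant, and $f\asymp g$ means $C^{-1}g\leq f\leq Cg$.

\section{Analytic orbits near a saddle-node}\label{s2}
Both profile equations will be reduced to an Abel equation
\begin{equation}\label{abel}
YY'+\theta Y^2=AY-\xi(\xi+\delta)c,\qquad {}'=\frac d{d\xi}.
\end{equation}
Here $A,c,\theta$ are real analytic functions of $(\xi,\delta)$ near $(0,0)$, with $A_0=A(0,0)>0$ and $c_0=c(0,0)>0$. The solutions are orbits of the field $(Y,\,AY-\theta Y^2-\xi(\xi+\delta)c)$. For small $\delta>0$, the point $(-\delta,0)$ is a saddle and $(0,0)$ is a node. Each orbit that tends to the node has one of two slopes there: the \emph{slow} one, which is positive and $O(\delta)$, or the \emph{fast} one, $A_0+O(\delta)$. For $\delta=0$ there is a unique formal solution $\hat Y=\sum_{j\geq2}Y_j\xi^j$.

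We shall use the Briot--Bouquet theorem \cite{H}: if $f$ is analytic, $f(0,Z_0)=0$ and $f_Z(0,Z_0)$ is not a positive integer, then $\xi Z'=f(\xi,Z)$ has a unique analytic solution with $Z(0)=Z_0$. When $f_Z(0,Z_0)<0$, its graph is an invariant manifold of a saddle, and so it depends continuously on parameters.

\subsection{Complex continuation of the separatrix}
Replace $(\xi,\delta,Y)$ by $(\Lambda\xi,\Lambda\delta,\Lambda A_0Y)$, where $\Lambda=A_0^2/c_0$. The coefficients $\theta,A,c$ become
\begin{equation}\label{norm}
\Lambda\theta(\Lambda\xi,\Lambda\delta),\qquad A(\Lambda\xi,\Lambda\delta)/A_0,\qquad c(\Lambda\xi,\Lambda\delta)/c_0.
\end{equation}
So in this section we assume $A_0=c_0=1$. Putting $Y=\xi(\xi+\delta)Z$, we obtain
\begin{equation}\label{Z}
\xi(\xi+\delta)Z'=F(\xi,Z):=A-\frac cZ-\big(2\xi+\delta+\theta\xi(\xi+\delta)\big)Z.
\end{equation}
Let $\mathcal B=\{Z\in\mathbb C:|Z-1|\leq\frac1{10}\}$. For small $|\xi|+\delta$ we have
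\begin{equation}\label{F}
|F(\xi,1)|\leq C(|\xi|+\delta),\qquad |F_Z-1|\leq\tfrac14\quad\text{on }\mathcal B.
\end{equation}
The substitution $\xi=\delta/(e^{-\delta t}-1)$, read as $\xi=-1/t$ if $\delta=0$, turns \eqref{Z} into $dZ/dt=F$. On the strip $|\im t|\leq\pi/\delta$ we have $|\xi|\leq C(\delta+|t|^{-1})$. The negative $t$-axis corresponds to $\xi>0$, and the line $\im t=\pi/\delta$ to $-\delta<\xi<0$.

\begin{lemma}\label{lemH}
There is $R>0$ such that, for all small $\delta\geq0$, the equation $dZ/dt=F$ has a holomorphic solution $H_\delta$ with values in $\mathcal B$ on
\[\{t:0\leq\im t\leq\pi/\delta,\ \max\{|\re t|,\im t\}\geq R\}.\]
It has the following properties.

(i) If $\delta>0$, then $H_\delta$ is real on $\im t=\pi/\delta$.

(ii) $H_\delta(-R)$ is continuous in $\delta\geq0$.

(iii) $\hat Y$ converges if and only if $H_0(-R)$ is real.
\end{lemma}

\begin{proof}
Put $W=Z-1$. On the part of the strip $0\leq\im t\leq\pi/\delta$ where $\max\{\re t,\im t\}\geq h$, consider
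\begin{equation}\label{int}
W(t)=-\int_0^\infty e^{-\sigma}\big(F(\xi,1+W)-W\big)(t+\sigma)\,d\sigma.
\end{equation}
Fix $h$ large. By \eqref{F}, for small $\delta$ the right side is a contraction on the continuous functions with $|W|\leq\frac1{10}$ that are holomorphic in the interior. Its fixed point gives a solution $H_\delta=1+W$ of $dZ/dt=F$. The iterates starting from $W=0$ are real on $\im t=\pi/\delta$ and pointwise continuous in $\delta$. They converge uniformly, so the fixed point has the same properties.

Estimating \eqref{int} in the norm $\sup_{\sigma\geq0}e^{-\sigma/2}|W(t+\sigma)|$ gives $|W(t)|\leq C(\delta+|t|^{-1})$. Hence, for $R$ large and $\delta$ small, Gronwall's inequality continues $H_\delta$ within $\mathcal B$ along each vertical segment from $t_1+ih$ to $t_1$, where $t_1\leq-R$. This proves existence, (i) and (ii).

Let $\delta=0$ and write $H^+=H_0$. The same construction in the lower half-plane gives a solution $H^-$. By uniqueness in \eqref{int}, the two agree on $[h,\infty)$. If $H^+(-R)=H^-(-R)$, they also agree on $(-\infty,-R]$, and together they form a bounded holomorphic function near $t=\infty$. The singularity at $\xi=0$ is then removable, so $\hat Y$ converges. Conversely, if $\hat Y$ converges, then $\hat Y/\xi^2-1$ solves \eqref{int} for large real $t$. Thus $H^\pm=\hat Y/\xi^2$ near infinity, and $H^+=H^-$ on $(-\infty,-R]$. We have shown that
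\begin{equation}\label{crit}
\hat Y\text{ converges}\quad\Longleftrightarrow\quad H^+(-R)=H^-(-R).
\end{equation}
Since $H^-(\bar t)=\overline{H^+(t)}$, this proves (iii).
\end{proof}

By (i), the graph of $Y_H=\xi(\xi+\delta)H_\delta<0$ over $(-\delta,0)$ is an orbit that joins the saddle to the node. We call it the \emph{separatrix}. The next lemma is a special case of the analytic dependence of the Martinet--Ramis invariants \cite{MR} on parameters.

\begin{lemma}\label{lemgen}
Let $\delta=0$. Suppose that the coefficients, normalized by $A_0=c_0=1$, are complex and depend holomorphically on a parameter in a connected open set $\mathcal O\subset\mathbb C$. Then the set of parameters for which $\hat Y$ converges either equals $\mathcal O$ or has no accumulation point in $\mathcal O$.
\end{lemma}

\begin{proof}
The proof of \eqref{crit} does not use that the coefficients are real. Locally in $\mathcal O$ we can fix $h$ and $R$, and then $H^\pm(-R)$ are holomorphic in the parameter. So the set in question is locally the zero set of a holomorphic function.
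\end{proof}

\subsection{Selection of analytic orbits}
An orbit that enters the node with the slow slope has, in general, only finite smoothness there. We now show that any continuous family of such orbits contains analytic members.

\begin{proposition}\label{propsel}
Assume that $\hat Y$ diverges. For all small $\delta>0$, suppose that the orbit through a given point, which depends continuously on $\delta$, tends to the node from $\xi>0$ with the slow slope. Then there is a sequence $\delta\to0^+$ for which this orbit extends to a solution $Y$ of \eqref{abel} that is analytic at $\xi=0$ and satisfies $Y<Y_H$ for small $\xi<0$. There is another such sequence with $Y>Y_H$.
\end{proposition}

\begin{proof}
Let $Z_\delta=1+O(\delta)$ be the real zero of $F(0,\cdot)$ in $\mathcal B$. The slow slope is $\delta Z_\delta$. Near the node, the given orbit is therefore a real solution $E$ of \eqref{Z} with $E(0^+)=Z_\delta$. Set
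\[\lambda=F_Z(0,Z_\delta)/\delta.\]
This number is continuous in $\delta>0$ and tends to $\infty$ as $\delta\to0$.

By \eqref{F}, a solution with values in $\mathcal B$ satisfies
\[|\xi|\frac d{d|\xi|}|Z-Z_\delta|\geq2|Z-Z_\delta|-C|\xi|/\delta\]
along each ray in $|\xi|\leq\delta/4$. Integrating toward the origin gives $Z=Z_\delta+O(|\xi|)$. It also shows that a solution which is close to $Z_\delta$ at one sufficiently small $\xi>0$ remains in $\mathcal B$ as $\xi$ decreases. Hence the estimate applies to $E$ for $\xi>0$, and to $H=H_\delta$ for $0\leq\arg\xi\leq\pi$. In both cases it is locally uniform in $\delta>0$.

The difference of two such solutions satisfies $(Z_1-Z_2)'=(\lambda/\xi+O(1))(Z_1-Z_2)$. Therefore
\[[Z_1,Z_2]:=\lim_{\xi\to0}\xi^{-\lambda}(Z_1-Z_2)\]
exists, is the same along all rays in their common sector, and vanishes only if $Z_1=Z_2$. By the local uniformity and dominated convergence, $D(\delta)=[H,E]$ is continuous in $\delta>0$.

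By Lemma \ref{lemH}, $H$ is not real on $\xi>0$ when $\delta$ is small. So $2i\im D=[H,\overline H]\neq0$, and $\arg D$ has a bounded continuous branch. It follows that $\arg D+\pi\lambda$ takes all large values. Thus there is a sequence $\delta\to0$ on which $De^{i\pi\lambda}$ is real and has a prescribed sign.

For such $\delta$ the number $\lambda$ is not an integer, because $D\notin\R$. The Briot--Bouquet theorem gives a real analytic solution $Z_a$ with $Z_a(0)=Z_\delta$. Since $H$ and $Z_a$ are real for $\xi<0$,
\begin{equation}\label{side}
\lim_{\xi\to0^-}|\xi|^{-\lambda}(H-Z_a)=e^{i\pi\lambda}[H,Z_a]=De^{i\pi\lambda}+e^{i\pi\lambda}[E,Z_a]
\end{equation}
is real. But $[E,Z_a]$ is real and $e^{i\pi\lambda}$ is not. Hence $[E,Z_a]=0$, that is, $E=Z_a$. By \eqref{side}, $H-Z_a$ has the prescribed sign for small $\xi<0$.
\end{proof}

\section{Existence of smooth self-similar profiles}\label{s3}
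We take $\tau^{-1}b_2\chi^{1-\alpha}u$ and $\chi v$ as new unknowns and rename the constants. Then \eqref{sys} becomes
\begin{equation}\label{nsys}
\begin{array}{l}
u_t=d_1\Delta u+\nabla\cdot(u\nabla v)+(a_1-bu-c_1v)u,\\
v_t=d_2\Delta v+uv^\alpha+(a_2-c_2v)v,
\end{array}
\end{equation}
with $d_1,d_2>0$ and $b=\tau b_1\chi^{\alpha-1}/b_2$. We treat the two cases
\[\text{(I)}\quad\alpha=0,\ b=0,\ n=7;\qquad\qquad\text{(II)}\quad\alpha=1,\ 0\leq b<\tfrac14,\ n=5.\]
For $0.43<\beta<\frac12$ we write
\[\kappa=1-2\beta,\qquad\mu=1+(1-\alpha)\kappa,\qquad r=1/\beta=2+\kappa r.\]
With $y=x/(T-t)^\beta\in\R^n$, the functions
\begin{equation}\label{ss}
\bar u=(T-t)^{-\mu}U(y),\qquad\bar v=(T-t)^{-\kappa}V(y)
\end{equation}
solve $u_t=\nabla\cdot(u\nabla v)-bu^2$, $v_t=uv^\alpha$ exactly when
\begin{equation}\label{prof}
\mu U+\beta y\cdot\nabla U=\nabla\cdot(U\nabla V)-bU^2,\qquad\kappa V+\beta y\cdot\nabla V=UV^\alpha.
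\end{equation}

We look for radial solutions. Let $\rho=|y|$, let a dot denote $\beta\rho\frac d{d\rho}$, and define $p,w$ by
\[UV^\alpha=\beta^2\rho^2p,\qquad\nabla V=\beta wy.\]
We also put
\begin{gather*}
\Sigma=p+w-1,\qquad J=2\beta p-w,\\
S=(n+2)\beta w-2+\alpha\big((1-b)U-(U-\kappa)w\big).
\end{gather*}
The second equation of \eqref{prof}, differentiated once, and the first equation give
\begin{equation}\label{pw0}
\dot w=\dot p+J,\qquad(1-w)\dot p-p\dot w=pS.
\end{equation}
Consequently
\begin{equation}\label{pw}
\Sigma\dot p=-pQ,\qquad\Sigma\dot w=G,\qquad\text{where }Q=S+J,\quad G=\Sigma J-pQ.
\end{equation}
This system is singular on the sonic line $\Sigma=0$, which the profile has to cross.

We call a positive radial solution $(U,V)\in C^\infty(\R^n)^2$ of \eqref{prof} \emph{admissible} if it has the following two properties.
\begin{itemize}
\item[(P1)] $U\asymp\jy^{-\mu r}$ and $V\asymp\jy^{-\kappa r}$. For every $j$, $|\nabla^jU|/U+|\nabla^jV|/V\leq C_j\jy^{-j}$.
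\item[(P2)] There is $\rho_s>0$ such that $\Sigma>0$ for $0<\rho<\rho_s$ and $\Sigma<0$ for $\rho>\rho_s$. Moreover $0<w<1$ on $[0,\rho_s]$ and $J>0$ on $(0,\rho_s]$.
\end{itemize}
From (P1) and \eqref{prof} we get
\begin{equation}\label{far}
|\dot U/U+\mu|+|\dot V/V+\kappa|+|w|+|\dot w|+\sqrt p\leq C\rho^{-r},\qquad\rho\geq1.
\end{equation}

\subsection{Profiles for the chemorepulsion system}
In case (I), put $k=9\beta-1$ and $w_0=\frac{2-2\beta}{7\beta}$. Then
\[Q=kw+2\beta p-2,\qquad G=w(1-w)-7\beta p(w-w_0).\]
Moreover
\begin{equation}\label{id}
k\Sigma=Q+(k-2\beta)(p-p_s),\qquad kJ=18\beta^2(p-p_*)-Q,
\end{equation}
where $p_s=\frac{9\beta-3}{7\beta-1}$ and $p_*=\frac1{9\beta^2}$. So the field $(-pQ,G)$ has two zeros in $p>0$, both on the line $Q=0$. They are the sonic point $P_s=(p_s,w_s)$ and the point $P_*=(p_*,w_*)$. We have
\[p_s-p_*=\frac{(9\beta-1)(9\beta^2-2\beta-1)}{9\beta^2(7\beta-1)}.\]
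The two points merge at $\beta_*=\frac{1+\sqrt{10}}9\approx0.4625$, where $P_s\approx(0.519,0.481)$ and $w_0\approx0.332$. We take $\beta$ slightly larger than $\beta_*$.

Along an orbit, $pQ\,dQ/dp=(k+2\beta)pQ-k\Sigma J$. Set
\[\xi=\ln(p/p_s),\qquad\delta=\ln(p_s/p_*),\qquad Y=Q/\sqrt{pp_s}.\]
Then $\beta$ is an analytic function of $\delta$, and \eqref{id} gives \eqref{abel} with
\begin{equation}\label{coefI}
\begin{gathered}
A=e^{\xi/2}\Big(k+2\beta+\frac{k-2\beta}k(1-e^{-\xi})-\frac{18\beta^2}k(1-e^{-\xi-\delta})\Big),\\
\xi(\xi+\delta)c=\frac{18\beta^2(k-2\beta)}k(e^\xi-1)(1-e^{-\xi-\delta}),\qquad\theta=\frac12-\frac1k.
\end{gathered}
\end{equation}

\begin{lemma}\label{lemdiv}
For the coefficients \eqref{coefI}, the series $\hat Y$ diverges.
\end{lemma}

\begin{proof}
For $\delta=0$ we have $k=\sqrt{10}$. The series $f=(A_0/c_0)\hat Y$ solves
\[\epsilon(ff'+\theta f^2)=\Big(\cosh\frac\xi2+h\sinh\frac\xi2\Big)f-2(\cosh\xi-1),\]
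where
\[\epsilon=\frac{c_0}{A_0^2}=\frac{118+73k}{220+607k}\approx0.16305018,\quad h=\frac{31+4k}{55+k}\approx0.75047114,\quad\theta\approx0.18377223.\]
Write
\[\cosh\frac\xi2+h\sinh\frac\xi2=\sum h_i\xi^i,\qquad 2(\cosh\xi-1)=\sum e_j\xi^j,\]
\[f=-\sum_{j\geq2}t_j\xi^j,\qquad f^2=-2\sum_{j\geq1}s_j\xi^{j+2}.\]
Then $t_2=-1$, $s_1=0$, $s_2=-\frac12$, and for $j\geq3$
\begin{equation}\label{rec}
t_j=\epsilon(j+1)s_{j-1}+2\epsilon\theta s_{j-2}-\sum_{i=1}^{j-2}h_it_{j-i}-e_j,\qquad s_j=t_j-\frac12\sum_{i=3}^{j-1}t_it_{j+2-i}.
\end{equation}
These numbers lie in $\mathbb Q(\sqrt{10})$. Ten steps of \eqref{rec} give the following values, rounded to the nearest integer.
\[
\begin{array}{c|cccccccccc}
j&3&4&5&6&7&8&9&10&11&12\\\hline
10^5t_j&4914&3332&3135&1897&1230&856&662&593&638&840\\
10^5s_j&4914&3212&2972&1687&1032&683&520&475&537&745
\end{array}
\]
We claim that
\begin{equation}\label{ind}
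t_l\geq\frac l{12}\,t_{l-1}>0\quad(l\geq4),\qquad t_l\leq\frac l6\,t_{l-1}\quad(l\geq9).
\end{equation}
The first inequality proves the lemma. The table gives \eqref{ind} for $l\leq12$. Let $j\geq13$, and assume \eqref{ind} for $l<j$.

For $3\leq i\leq(j+1)/2$, the lower bound in \eqref{ind} gives $t_it_{j+1-i}\leq B_it_{j-1}$, where
\[B_i=12^{i-2}\,t_i\,\frac{(j_i+1-i)!}{(j_i-1)!},\qquad j_i=\max\{13,2i-1\}.\]
From the table, $B_3+\dots+B_7<0.2$ and $B_8<0.012$. For $i\geq8$ in this range, the upper bound in \eqref{ind} gives
\[\frac{B_{i+1}}{B_i}\leq\frac{(i+1)^2}{i(2i-1)}<0.7.\]
So $\sum B_i<\frac14$, and $\frac34t_{j-1}\leq s_{j-1}\leq t_{j-1}$. From the previous step, or from the table if $j=13$, we also have $0\leq s_{j-2}\leq t_{j-2}\leq t_{j-1}$.

Since $t_{j-1}\geq t_{12}$, we have $t_l\leq6t_{j-1}$ for $3\leq l<j$. Therefore
\[0.375\,t_{j-1}\leq\sum_{i=1}^{j-3}h_it_{j-i}\leq\Big(h_1+h_2+6\sum_{i\geq3}h_i\Big)t_{j-1}\leq0.612\,t_{j-1}.\]
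Finally $|h_{j-2}-e_j|\leq10^{-6}t_{j-1}$. Inserting these bounds in \eqref{rec}, we obtain
\[\frac j{12}\leq0.122(j+1)-0.62\leq\frac{t_j}{t_{j-1}}\leq0.164(j+1)-0.3\leq\frac j6.\]
This closes the induction.
\end{proof}

\begin{proposition}\label{propI}
In case (I), admissible profiles exist for a sequence of exponents $\beta$ decreasing to $\frac{1+\sqrt{10}}9$.
\end{proposition}

\begin{proof}
We start at $\rho=0$, where $p=\infty$. With $\sigma=1/p$, the orbits satisfy
\[\sigma\big(2\beta+(kw-2)\sigma\big)\frac{dw}{d\sigma}=\sigma w(1-w)-7\beta(w-w_0).\]
The Briot--Bouquet theorem gives an analytic solution $w=w_0+\frac{w_0(1-w_0)}{9\beta}\sigma+\cdots$. On it, $Q>0$ and $G>0$ for small $\sigma>0$. By \eqref{pw}, $\rho\,d\sigma/d\rho=2\sigma(1+O(\sigma))$. Hence $\sigma/\rho^2$ is positive and analytic in $\rho^2$, and $U$ and $w$ are smooth at $y=0$.

We follow this orbit under the field $(-pQ,G)$ in the region
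\[\{p>p_s,\ w>w_0,\ Q>0,\ G>0\}.\]
There $p$ decreases and $w$ increases. Also $w<w_s$ on the orbit, since $G(p,w_s)<0$ for $p>p_s$. On the boundary piece $Q=0$, the derivative of $Q$ along the field is $kG=k\Sigma J>0$, by \eqref{id}. On the piece $G=0$, the derivative of $G$ is $7\beta(w-w_0)pQ>0$. On $p=p_s$, the conditions $Q\geq0$ and $w\leq w_s$ leave only the point $P_s$. So the orbit stays in the region and tends to $P_s$.

Along it, $\Sigma>0$ and $J>J(P_s)>0$ by \eqref{id}. Moreover $0<Q<2\beta(p-p_s)$, so the limit of $Y/\xi$ is at most $2\beta$. Since $A_0=k+2\beta$, this limit is the slow slope.

By Lemma \ref{lemdiv} and Proposition \ref{propsel}, there is a sequence $\beta\downarrow\beta_*$ for which the orbit continues analytically through $P_s$, with $Y<Y_H$. Both $Q$ and $\Sigma$ have a simple zero at $p=p_s$, with positive derivative in $p$. Thus $\dot p=-pQ/\Sigma$ is analytic and negative there, and the solution crosses the sonic line smoothly at a finite radius $\rho_s$.

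Beyond $P_s$, increasing $\rho$ corresponds to the field $(pQ,-G)$, and the orbit lies below the separatrix in the $(p,w)$-plane. It cannot cross the separatrix or the line $p=0$. It cannot cross the segment $\{w=w_*,\ 0<p<p_*\}$, where $G>0$. Nor can it cross the line $w=-M$ for $M$ large, where $G<0$. So it stays in a bounded region in which $Q<0$, and hence $\Sigma<0$ by \eqref{id}.

As $p$ decreases, either $p\to0$ or the orbit tends to $P_*$. The second case is impossible, since the separatrix is the only orbit that tends to the saddle $P_*$ from $p>p_*$. As $p\to0$, the quotient $Q/\Sigma$ lies between positive constants. Hence $\rho\to\infty$, and
\[\dot w=-w+O(p),\qquad\dot p=-p\big(2+O(|w|+p)\big).\]
This gives first $w\to0$, and then $w=O(\rho^{-r})$ and $p\asymp\rho^{-2r}$. Differentiating \eqref{pw} gives the same upper bounds for all dot derivatives.

By \eqref{pw0}, the functions $U=\beta^2\rho^2p$ and $V=\beta^2\rho^2(p-w)/\kappa$ satisfy $\nabla V=\beta wy$ and \eqref{prof}. The dot derivative of $\rho^{\kappa r}V$ is $\rho^{\kappa r}U>0$. So $V>0$, and $\rho^{\kappa r}V$ has a finite positive limit at infinity. This proves (P1) and (P2).
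\end{proof}

\subsection{Profiles for the Lotka--Volterra system}
In case (II), put $\sigma=\beta^2\rho^2/V$. Then
\begin{equation}\label{pwII}
p=\frac U\sigma,\qquad w=\frac{U-\kappa}\sigma,\qquad J=\frac{\kappa(1-U)}\sigma,\qquad\Sigma=\frac{2U-\kappa-\sigma}\sigma.
\end{equation}
System \eqref{prof} is equivalent to
\begin{equation}\label{Us}
\dot\sigma=\sigma(1-U),\qquad(2U-\kappa-\sigma)\dot U=U(1+bU)\big(\sigma-g(U)\big),
\end{equation}
where
\[g(U)=\frac{(U+5\beta-1)(U-\kappa)}{1+bU}.\]
The function $g$ is negative on $(0,\kappa)$ and increasing on $[\kappa,1]$. Let $\beta_*(b)$ be the positive root of
\begin{equation}\label{bstar}
10\beta^2=(1+b)(1+2\beta).
\end{equation}
As $b$ runs over $[0,\frac14]$, this root increases from $\frac{1+\sqrt{11}}{10}>0.43$ to $\frac12$. For $\beta=\beta_*$,
\begin{equation}\label{gp}
g(1)=1+2\beta=2-\kappa,\qquad g_U(1)=\frac{(1-\beta)(1+10\beta)}{1+b}>2.
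\end{equation}

The function $(1+bU)(2U-\kappa-g)$ is a concave quadratic in $U$. It is positive at $U=\kappa$, and it is negative at $U=1$ if $\beta>\beta_*$. It then has exactly one root $U_s\in(\kappa,1)$, and $U_s\to1$ as $\beta\downarrow\beta_*$. In the $(U,\sigma)$-plane, let $P_s=(U_s,g(U_s))$ and $P_*=(1,g(1))$. Set
\[\xi=U_s-U,\qquad\delta=1-U_s,\qquad Y=\sigma-g(U),\qquad e=(2U-\kappa-g)/\xi.\]
Again $\beta$ is analytic in $\delta$, and the orbits of \eqref{Us} satisfy \eqref{abel} with
\begin{equation}\label{coefII}
A=g_U+\frac{(\xi+\delta)(g-\xi e)}{U(1+bU)},\qquad c=\frac{ge}{U(1+bU)},\qquad\theta=-\frac{\xi+\delta}{U(1+bU)}.
\end{equation}
By \eqref{gp}, we have $A_0=g_U(1)$, $e(0,0)=A_0-2>0$ and $c_0=(1+2\beta_*)(A_0-2)/(1+b)>0$.

\begin{lemma}\label{lemdiv2}
There is a finite set $\mathcal E$ such that, for the coefficients \eqref{coefII}, the series $\hat Y$ diverges for every $b\in[0,\frac14)\setminus\mathcal E$.
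\end{lemma}

\begin{proof}
Let $\delta=0$. We regard $\beta$ as a complex parameter and define $b$ by \eqref{bstar}. Let $\mathcal O$ be the complex plane with $0$, $-\frac12$ and the finitely many roots of $A_0=2$ removed. Since $\Lambda=A_0^2/c_0$, the normalized coefficients \eqref{norm} are holomorphic for $\beta\in\mathcal O$, including at the zeros of $A_0$.

At $\beta=1\in\mathcal O$ we have $A_0=0$, and the normalized equation is $YY'=Y-\xi^2$. Its formal solution has $Y_2=1$ and
\[Y_j=\frac{j+1}2\sum_{i=2}^{j-1}Y_iY_{j+1-i}\geq\frac{j+1}2Y_{j-1},\qquad j\geq3,\]
so it diverges. By Lemma \ref{lemgen}, $\hat Y$ converges for at most finitely many $\beta$ in the compact interval $[\beta_*(0),\frac12]\subset\mathcal O$.
\end{proof}

\begin{proposition}\label{propII}
In case (II) with $b\notin\mathcal E$, admissible profiles exist for a sequence of exponents $\beta$ decreasing to $\beta_*(b)$.
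\end{proposition}

\begin{proof}
At $(U,\sigma)=(\kappa,0)$ the Briot--Bouquet exponent of \eqref{Us} is $-\frac32$. So there is an analytic orbit $U=\kappa+\frac{1+b\kappa}{5\beta}\sigma+\cdots$. As before, $\sigma/\rho^2$ is positive and analytic in $\rho^2$. Thus $U$ and $V$ are smooth and positive at $y=0$, and $0<w(0)<1$.

The orbit starts in the region $\{\kappa<U<U_s,\ g(U)<\sigma<2U-\kappa\}$. Multiply the vector field of \eqref{Us} by $2U-\kappa-\sigma$. On the curve $\sigma=g$ only $\sigma$ increases, and on the line $\sigma=2U-\kappa$ only $U$ increases. Hence the region is positively invariant, and the orbit tends monotonically to $P_s$. By \eqref{pwII}, $J>0$ and $0<w\leq\frac{1+bU}{U+5\beta-1}<1$ up to and including $P_s$. The bounds $0<Y<\xi e$ exclude the fast slope.

By Lemma \ref{lemdiv2} and Proposition \ref{propsel}, there is a sequence $\beta\downarrow\beta_*$ for which the orbit continues analytically through $P_s$, with $Y>Y_H$. At $P_s$ we have $d\sigma/dU=g_U+O(\delta)>0$ and $\dot\sigma>0$. So the crossing is smooth in $\rho$. The orbit then enters the region
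\[\{0<U<1,\quad\sigma>g(U_s),\quad\text{and }\sigma>g(U)+Y_H\text{ if }U>U_s\}.\]
In this region $\Sigma<0$. This is clear for $U\leq U_s$. For $U>U_s$ it follows from $2U-\kappa-\sigma<\xi e-Y_H=\xi(e+O(\delta))<0$.

Along the orbit $\sigma$ increases. The orbit cannot cross the line $U=0$ or the separatrix. It cannot reach the half-line $\{U=1,\ \sigma>g(1)\}$, where $\dot U<0$. It cannot tend to the saddle $P_*$, since it is not the separatrix. Therefore $\sigma\to\infty$. Once $\sigma>g(1)$, the function $U$ decreases, and
\[\dot U=-U(1+bU)\big(1+O(1/\sigma)\big),\qquad\dot\sigma=\sigma(1-U).\]
Thus $\rho\to\infty$ and $U\asymp1/\sigma\asymp\rho^{-r}$. The quotients $\dot U/U$ and $\dot\sigma/\sigma$ are smooth functions of $(U,1/\sigma)$ near $(0,0)$, which gives the derivative bounds in (P1).
\end{proof}

\subsection{A monotonicity property of the profiles}
The next inequality will provide the damping of high derivatives inside the sonic sphere.

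\begin{lemma}\label{lemmon}
The profiles of Propositions \ref{propI} and \ref{propII} satisfy
\[-\frac{\dot p}{2p}(1-w)>\max\{\dot w,0\},\qquad0<\rho\leq\rho_s.\]
\end{lemma}

\begin{proof}
Let $q=p/(1-w)$ and
\[M=-\dot p-2q\dot w=-(1+2q)\dot p-2qJ.\]
Since $J>0$, it is enough to prove that $M>0$. By \eqref{pw},
\[\Sigma M=p(1+2q)K,\qquad K=S+\frac{3J}{1+2q}.\]
As $\rho\to0$ we have $\dot p/p\to-2\beta$ and $\dot w\to0$, so $M>0$ for small $\rho$. Suppose that $M$ has a first zero $\rho_1\leq\rho_s$. Then $K>0$ on $(0,\rho_1)$ and $K(\rho_1)=0$, so $\dot K(\rho_1)\leq0$.

At $\rho_1$ we have $\dot p=-2q\dot w$, and hence
\[\dot w=\frac J{1+2q}>0,\qquad\dot q=-\frac{q\dot w}{1-w}<0,\qquad\dot J=-(1+4\beta q)\dot w>-(1+2q)\dot w.\]
Thus $\dot K>\dot S-3\dot w$. In case (I), $\dot S=9\beta\dot w>3\dot w$, which is a contradiction.

In case (II), let $\Theta=U-\kappa=\kappa w/(p-w)\in(0,1)$. Then
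\[S=7\beta w-2+(1-b)\kappa+\Theta(1-b-w).\]
For fixed $\Theta$ this expression increases with $w$. It is positive at $w_b=\frac{1-b}{1+b}$, because \eqref{bstar} gives
\[7\beta w_b\geq\frac7{5\beta_*}+\frac{14}5-7\beta_*>2.\]
Since $S(\rho_1)<0$, we get $w<w_b$ at $\rho_1$. Equivalently, $(1-b-w)(1+w)>w(1-w)$. At the same point,
\[\frac{\dot\Theta}\Theta=\Big(\frac1w+\frac{1+2q}{p-w}\Big)\dot w\geq\frac{1+w}{w(1-w)}\dot w.\]
Therefore $\dot S=(7\beta-\Theta)\dot w+(1-b-w)\dot\Theta\geq7\beta\dot w>3\dot w$. This is again a contradiction.
\end{proof}

\section{Stability analysis of the linearized operator}\label{s4}
From now on we fix one of the profiles just constructed. For $z=(\varphi,\psi)$, not necessarily radial, the linearization at $(U,V)$ in similarity variables is
\[\mathcal Lz=\begin{pmatrix}
-\mu\varphi-\beta y\cdot\nabla\varphi+\nabla\cdot(U\nabla\psi+\varphi\nabla V)-2bU\varphi\\
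-\kappa\psi-\beta y\cdot\nabla\psi+V^\alpha\varphi+\alpha U\psi
\end{pmatrix}.\]
The quadratic remainder and the diffusion operator are
\[\mathcal N(z)=\big(\nabla\cdot(\varphi\nabla\psi)-b\varphi^2,\ \alpha\varphi\psi\big),\qquad\mathcal Dz=(d_1\Delta\varphi,\ d_2\Delta\psi).\]

\subsection{Weighted spaces}
Let $\eta=\frac9{10}\kappa r$. For $m\geq4$, let $\mathcal X_m$ be the completion of $C_c^\infty(\R^n)^2$ in the norm
\[\|z\|_m^2=\int_{\R^n}\jy^{-n-2\eta}\Big(\sum_{j=0}^m\jy^{2j}\frac{|\nabla^j\varphi|^2}{U^2}+\sum_{j=0}^{m+1}\jy^{2j}\frac{|\nabla^j\psi|^2}{V^2}\Big)dy.\]
We write $\|\nabla z\|_m^2=\sum_i\|\partial_iz\|_m^2$, so that $\|\nabla z\|_m\leq C\|z\|_{m+1}$.

Since $\eta<\kappa r$, each weight above is comparable to $\jy^l$ for some $l>-n$. For such $l$, we have $\nabla\cdot(\jy^ly)\geq\min\{n,n+l\}\jy^l$. Integration by parts then gives Hardy's inequality $\int\jy^lf^2\leq C\int\jy^{l+2}|\nabla f|^2$ for $f\in C_c^\infty$. Hence the two terms of highest order define an equivalent norm on $\mathcal X_m$.

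For $R=2,4,8,\dots$, let $[f]_{m,R}$ be the $H^m$ norm of $f(R\,\cdot)$ on $\{\frac12<|y|<2\}$. For $R=1$, use the ball $\{|y|<2\}$ instead. We call these the shell norms. With $[z]_{m,R}=[\varphi/U]_{m,R}+[\psi/V]_{m+1,R}$, property (P1) gives
\begin{equation}\label{shell}
\|z\|_m^2\asymp\sum_RR^{-2\eta}[z]_{m,R}^2.
\end{equation}
Since $m>n/2$, the space $H^m$ is an algebra that embeds in $L^\infty$. In particular,
\begin{equation}\label{pt}
\frac{|\varphi|}U+\frac{|\psi|+\jy|\nabla\psi|}V\leq C\jy^\eta\|z\|_m.
\end{equation}
The algebra property and (P1) also give
\[[\mathcal N(z)]_{m,R}\leq CR^{-r}[z]_{m,R}[z]_{m+1,R},\qquad[z]_{m+1,R}\leq C\big([z]_{m,R}+R[\nabla z]_{m,R}\big).\]
As $1+\eta<r$, we conclude from \eqref{shell} that
\begin{equation}\label{N}
\|\mathcal N(z)\|_m\leq C\|z\|_m\big(\|z\|_m+\|\nabla z\|_m\big).
\end{equation}

\subsection{Energy estimates and unstable modes}

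\begin{lemma}\label{lemen}
For every sufficiently large $m$, there are an equivalent inner product $(\cdot,\cdot)_m$ on $\mathcal X_m$ and constants $C,R_0>0$ such that, for $z\in C_c^\infty(\R^n)^2$,
\begin{align}
(\mathcal Lz,z)_m&\leq-\tfrac45\kappa\,(z,z)_m+C\|z\|^2_{L^2(|y|<R_0)},\label{eL}\\
(\mathcal Dz,z)_m&\leq-C^{-1}\|\nabla z\|_m^2+C\|z\|_m^2.\label{eD}
\end{align}
\end{lemma}

\begin{proof}
We first choose a weight. Let $a_0=\beta+\dot p/(2p)$, which is the dot derivative of $\ln\sqrt{UV^\alpha}$. For $a\in\R$ and $\dot w_+=\max\{\dot w,0\}$, consider
\[\mathcal Q_a=\big((\beta-a)(1-w)-\dot w_+\big)e_1^2+(\beta-a)e_2^2-2|a_0-a|\sqrt p\,e_1e_2,\qquad e_1,e_2\geq0.\]
This form is concave in $a$. At each radius, the values of $a$ for which it is positive definite therefore form an interval.

For $0\leq\rho\leq\rho_s$ the interval contains $a_0$, by Lemma \ref{lemmon} and because $w(0)<1$. For $\rho>\rho_s$ it contains $a_0-l$ for all large $l$. Indeed,
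\[\mathcal Q_{a_0-l}=\mathcal Q_{a_0}+l\big((1-w)e_1^2+e_2^2-2\sqrt p\,e_1e_2\big),\]
and the last form is positive definite when $\Sigma<0$. For large $\rho$ the interval also contains $\beta-1/\rho$, by \eqref{far}. A partition of unity now gives a smooth function $a(\rho)$, equal to $a_0$ near $0$ and to $\beta-1/\rho$ near infinity, with
\begin{equation}\label{Qpos}
\mathcal Q_a\geq C^{-1}\jy^{-1}(e_1^2+e_2^2).
\end{equation}
Define $\phi$ by $\dot\phi=a\phi$, with $\phi=\sqrt{UV^\alpha}$ near $0$. Then $\phi$ is smooth and positive, and it is a multiple of $\rho e^{r/\rho}$ for large $\rho$.

We now take
\[e_1^2=\frac{V^\alpha}U|\nabla^m\varphi|^2,\qquad e_2^2=|\nabla^{m+1}\psi|^2,\qquad\omega=\frac{\phi^{2m}\jy^{-n-2\eta}}{UV^\alpha},\]
where the norms are those of the full derivative tensors. We set $(z,z)_m=\int\omega(e_1^2+e_2^2)$. By (P1) and Hardy's inequality, this is equivalent to $\|z\|_m^2$. Each of the two weights $W=\omega V^\alpha/U$ and $W=\omega$ satisfies $|\Delta W|\leq CW$. So integration by parts gives \eqref{eD}.

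To prove \eqref{eL}, we differentiate $\mathcal Lz$ and integrate by parts. We write $\varphi_I=\partial_I\varphi$ and sum over ordered $m$-tuples $I$. Two kinds of terms will be treated as errors.
\begin{itemize}
\item[(a)] Terms bounded by $C_*\int\omega\jy^{-2}(e_1^2+e_2^2)$, with $C_*$ \emph{independent of $m$}.
\item[(b)] Terms bounded by $C_m\|z\|_m\|\jy^{-1}z\|_{m-1}$.
\end{itemize}
Apart from the first two terms in each row, every term of $\mathcal L$ gains a factor $\jy^{-r}$ relative to the weights, by (P1). Thus all products in Leibniz's rule that contain a derivative of $z$ of less than top order are of kind (b). The top-order products with coefficients $\Delta V$, $bU$ or $\alpha U$, and the one coming from $\nabla U\cdot\nabla\psi_I$, are of kind (a). Three groups of terms remain.

The first two terms in each row contribute
\[-\int\omega\big(\beta\eta+m(\beta-a)\big)(e_1^2+e_2^2),\]
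up to an error of kind (a). Here we have used \eqref{far}.

The term $\nabla V\cdot\nabla\varphi$ contributes $-m\int\omega\,aw\,e_1^2$ through integration by parts, up to an error of kind (a). It also gives $m$ commutator terms that contain $\nabla^2V$, whose eigenvalues are $\beta w$ and $\beta w+\dot w$. Their sum is at most $m\int\omega(\beta w+\dot w_+)e_1^2$.

The coupling terms $U\Delta\psi$ and $V^\alpha\varphi$ contribute
\[\int\omega V^\alpha\Big(\nabla\cdot(\varphi_I\nabla\psi_I)+(m+1)\varphi_I\nabla\psi_I\cdot\nabla\ln V^\alpha+m\,(\nabla\ln U\cdot\nabla\varphi_{I'})\,\Delta\psi_{I'}\Big),\]
where $I'$ runs over ordered $(m-1)$-tuples. To the last term we apply the identity
\[\int\mathbf g_i\big(\partial_if\,\Delta h-\nabla f\cdot\nabla\partial_ih\big)=\int f\big(\partial_l\mathbf g_i\,\partial_i\partial_lh-(\nabla\cdot\mathbf g)\Delta h\big),\]
with $\mathbf g=\omega V^\alpha\nabla\ln U$, $f=\varphi_{I'}$ and $h=\psi_{I'}$. The right side is of kind (b). Up to errors, the coupling terms therefore equal
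\[m\int\omega V^\alpha\varphi_I\nabla\psi_I\cdot\nabla\ln\frac{UV^\alpha}{\phi^2}\leq2m\int\omega|a_0-a|\sqrt p\,e_1e_2.\]

Adding the three groups and using $\beta\eta=\frac9{10}\kappa$, we obtain
\[(\mathcal Lz,z)_m\leq-\tfrac9{10}\kappa(z,z)_m-\int\omega\big(m\mathcal Q_a-C_*\jy^{-2}(e_1^2+e_2^2)\big)+C_m\|z\|_m\|\jy^{-1}z\|_{m-1}.\]
By \eqref{Qpos}, the integrand is nonnegative for large $m$. For each $\varepsilon>0$, the decay of $\jy^{-1}$ and interpolation on a large ball give
\[\|\jy^{-1}z\|_{m-1}\leq\varepsilon\|z\|_m+C\|z\|_{L^2(|y|<R_0)}\]
with suitable $C$ and $R_0$. This proves \eqref{eL}.
\end{proof}

We fix $m$ so large that Lemma \ref{lemen} holds for both $m$ and $m+2$.

\begin{proposition}\label{propsg}
The equation $z_s=\mathcal Lz$ defines a strongly continuous semigroup $e^{s\mathcal L}$ on $\mathcal X_m$. There are numbers $\gamma\in(\frac35\kappa,\frac7{10}\kappa)$ and $\gamma_1<\gamma$, and a projection $\Pi$ of finite rank that commutes with the semigroup, with the following properties.

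(i) $\|e^{s\mathcal L}(1-\Pi)z\|_m\leq Ce^{-\gamma s}\|z\|_m$ for $s\geq0$.

(ii) On $\mathcal Y=\Pi\mathcal X_m$ there is a Euclidean inner product, with norm $|\cdot|$, such that $\mathcal L\mathbf e\cdot\mathbf e\geq-\gamma_1|\mathbf e|^2$.

(iii) There is a linear map $\iota:\mathcal Y\to C_c^\infty(\R^n)^2$ with $\Pi\iota\mathbf e=\mathbf e$.
\end{proposition}

\begin{proof}
Eliminating $\varphi$ from $z_s=\mathcal Lz$ gives a linear strictly hyperbolic equation of second order for $\psi$. Its coefficients are smooth and its propagation speed is $O(\jy)$. Data in $C_c^\infty$ therefore have a unique global solution, which stays in $C_c^\infty$. By \eqref{eL} and density, the solution operators extend to a strongly continuous semigroup, and
\[(e^{\mathcal L}z,e^{\mathcal L}z)_m\leq e^{-8\kappa/5}(z,z)_m+C\int_0^1\|e^{s\mathcal L}z\|^2_{L^2(|y|<R_0)}\,ds.\]
By Rellich's theorem and dominated convergence, the integral tends to zero along any weakly null sequence. So the essential norm of $e^{\mathcal L}$ is at most $e^{-4\kappa/5}$. Outside the disc of that radius, its spectrum consists of isolated eigenvalues of finite multiplicity.

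Choose $\gamma$ so that the circle of radius $e^{-\gamma}$ avoids the spectrum. Let $\Pi$ be the Riesz projection for the part of the spectrum outside this circle. It is real and has finite rank. The spectral radius formula gives (i). On $\mathcal Y$, the eigenvalues of the generator have real parts larger than $-\gamma$, which gives (ii). Finally, the image of $C_c^\infty(\R^n)^2$ under $\Pi$ is dense in $\mathcal Y$, hence equal to $\mathcal Y$. This gives (iii).
\end{proof}

\section{Finite-time blow-up}\label{s5}
\subsection{Preliminaries and local solutions}
We consider domains $\Omega\subset\R^N$, $N\geq n$, and sets $\Gamma\subset\Omega$ as follows.
\begin{itemize}
\item[$(G_n)$] $\Omega$ is smooth and bounded. If $N=n$, then $\Gamma=\{x_0\}$ for an arbitrary point $x_0\in\Omega$. If $N>n$, write $x=(x',x'')\in\R^{n-1}\times\R^{N-n+1}$. Then $\Omega$ is invariant under orthogonal maps of $x''$, and $\Gamma=\{x'=x_0',\ |x''|=|x_0''|\}$ for some $x_0\in\Omega$ with $x_0''\neq0$.
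\end{itemize}
After a translation, every ball is such a domain. Put $X=x-x_0$ if $N=n$, and $X=(x'-x_0',|x''|-|x_0''|)\in\R^n$ otherwise. Then $|X|=\operatorname{dist}(x,\Gamma)$. For functions of $X$,
\[\Delta u=\Delta_Xu+\mathbf a\cdot\nabla_Xu,\qquad\nabla\cdot(u\nabla v)=\nabla_X\cdot(u\nabla_Xv)+u\,\mathbf a\cdot\nabla_Xv.\]
Here $\mathbf a=0$ if $N=n$, and $\mathbf a=(0,\dots,0,\frac{N-n}{|x_0''|+X_n})$ otherwise.

Fix $\ell>0$ so small that $\{|X|\leq6\ell\}\subset\Omega$ and $\mathbf a$ is smooth on this set. Choose smooth functions $\zeta_0,\zeta,\zeta_1$ of $|X|$, with values in $[0,1]$, such that
\[
\begin{array}{ll}
\zeta_0=0\text{ for }|X|\leq\ell,\quad&\zeta_0=1\text{ for }|X|\geq2\ell,\\
\zeta=1\text{ for }|X|\leq3\ell,&\zeta=0\text{ for }|X|\geq4\ell,\\
\zeta_1=1\text{ for }|X|\leq4\ell,&\zeta_1=0\text{ for }|X|\geq5\ell.
\end{array}
\]
For small $T>0$ we use the variables
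\[y=X/(T-t)^\beta,\qquad s=-\ln(T-t)\geq s_0=-\ln T,\qquad\nu=e^{-\kappa s}.\]
Define $\bar u,\bar v$ by \eqref{ss}. By (P1), all their spatial derivatives are bounded on $\ell\leq|X|\leq6\ell$, uniformly in $t<T$ and in $T$.

For $\mathbf e\in\mathcal Y$ with $|\mathbf e|\leq1$, let $(\varphi_0,\psi_0)=T^\gamma\iota\mathbf e$ and set
\begin{equation}\label{data}
\begin{array}{l}
u_0=\zeta_1T^{-\mu}(U+\varphi_0)(X/T^\beta)+\ell(1-\zeta_1),\\[2pt]
v_0=\zeta_1T^{-\kappa}(V+\psi_0)(X/T^\beta)+\ell(1-\zeta_1).
\end{array}
\end{equation}
For small $T$ we have $|\varphi_0|\leq U/2$ and $|\psi_0|\leq V/2$, and these perturbations are supported in $|X|<\ell$. So the data are smooth, positive, and constant near $\partial\Omega$.

By the local theory of parabolic systems \cite{A}, the Neumann problem for \eqref{nsys} has a unique smooth positive solution with these data. It can be continued as long as $\|u\|_{L^\infty}+\|v\|_{W^{1,\infty}}$ stays bounded. On compact time intervals it depends continuously on $\mathbf e$, together with its derivatives. By uniqueness, it keeps the symmetry in $x''$. We define
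\[z(y,s)=\zeta\cdot\big((T-t)^\mu u-U,\ (T-t)^\kappa v-V\big).\]
Then $z(\cdot,s)\in C_c^\infty(\R^n)^2$ and $z(s_0)=e^{-\gamma s_0}\iota\mathbf e$. In the next two lemmas $T$ is sufficiently small, and the constants do not depend on $T$, $\mathbf e$ or $s_1$.

\begin{lemma}\label{lemout}
Suppose that the solution exists and $\|z\|_{m+2}\leq1$ on $[s_0,s_1]$. Then $u+v+|\nabla v|\leq C$ for $|X|\geq2\ell$ on this interval. Moreover
\begin{equation}\label{zeq}
z_s=\mathcal Lz+\nu\mathcal Dz+\mathcal N(z)+\mathcal F,\qquad\|\mathcal F\|_j\leq C\nu(1+\|\nabla z\|_j)\quad(j=m,\ m+2).
\end{equation}
\end{lemma}

\begin{proof}
Since $\beta\eta<\frac15$, estimate \eqref{pt} gives
\begin{equation}\label{ann}
u+v+|\nabla v|\leq C(T-t)^{-1/5},\qquad\ell\leq|X|\leq2\ell.
\end{equation}
Let $f$ and $g$ denote the reaction terms in \eqref{nsys}. The functions $\zeta_0u$ and $\zeta_0v$ satisfy Neumann conditions and
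\begin{align*}
(\partial_t-d_1\Delta)(\zeta_0u)&=\nabla\cdot(\zeta_0u\nabla v-2d_1u\nabla\zeta_0)+d_1u\Delta\zeta_0-u\nabla v\cdot\nabla\zeta_0+\zeta_0f,\\
(\partial_t-d_2\Delta)(\zeta_0v)&=-2d_2\nabla\zeta_0\cdot\nabla v-d_2v\Delta\zeta_0+\zeta_0g.
\end{align*}
Their initial values are bounded in $C^2$, uniformly in $T$. For $t\leq1$, the Neumann operators $\nabla e^{t\Delta}$ and $e^{t\Delta}\nabla\cdot$ have norms $O(t^{-1/2})$ on $L^\infty$, by the Gaussian gradient bound for the heat kernel.

Let $M(t)$ be the supremum of $\|\zeta_0u\|_{L^\infty}+\|\zeta_0v\|_{W^{1,\infty}}$ over $[0,t]$. All terms above are at most quadratic in $(u,v,\nabla v)$. So Duhamel's formula and \eqref{ann} give
\begin{equation}\label{duh}
M(t)\leq C+C\int_0^t(t-t')^{-1/2}\big((T-t')^{-2/5}+M(t)^2\big)dt'\leq C+CT^{1/2}M(t)^2.
\end{equation}
For small $T$, continuity yields $M\leq C$.

We now apply interior $L^p$ and Schauder estimates \cite{LSU} to the two equations in turn, on shrinking subsets of $2\ell<|X|<6\ell$. These estimates hold up to $t=0$, and all derivatives of the data are uniformly bounded there. Hence each spatial derivative of $u$ and $v$ is uniformly bounded on $3\ell\leq|X|\leq4\ell$.

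Let $(\hat U,\hat V)=(U,V)+z$. Substitution in \eqref{nsys} gives the equation in \eqref{zeq} with $\mathcal F=\zeta\mathcal F_0+\mathcal F_1$, where
\[\mathcal F_0=\nu\mathcal D(U,V)+e^{-\beta s}\begin{pmatrix}\nu d_1\mathbf a\cdot\nabla\hat U+\hat U\mathbf a\cdot\nabla\hat V\\\nu d_2\mathbf a\cdot\nabla\hat V\end{pmatrix}+\begin{pmatrix}(a_1e^{-s}-c_1e^{-2\beta s}\hat V)\hat U\\(a_2e^{-s}-c_2e^{-2\beta s}\hat V)\hat V\end{pmatrix}.\]
The term $\mathcal F_1$ comes from the cut-off. It has the form $(e^{-(1+\mu)s}f_1,e^{-(1+\kappa)s}f_2)$, where $f_1,f_2$ are supported in $3\ell\leq|X|\leq4\ell$. They are polynomials in $u,v,\bar u,\bar v,\zeta,\mathbf a$ and their $X$-derivatives, so all their $X$-derivatives are bounded. By \eqref{shell} and (P1), $\|\mathcal F_1\|_j\leq Ce^{-s}$.

As functions of $y$, the factors $\zeta$ and $\zeta\mathbf a$ have uniformly bounded shell norms of every order. The shell norms of $\hat V$ of order $j+1$ are bounded because $\eta<\kappa r$. The sum in \eqref{shell} is finite for $(U,V)$ and its derivatives because $\eta>0$. Since $\beta>\kappa$, the algebra property gives $\|\zeta\mathcal F_0\|_j\leq C\nu(1+\|\nabla z\|_j)$.
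\end{proof}

The term $\mathcal N$ loses one derivative. We recover it from diffusion, which is possible as long as $z$ is much smaller than $\nu^{1/2}$. This is why we chose $\gamma>\frac35\kappa$.

\begin{lemma}\label{lemboot}
Suppose that the solution exists and $|\Pi z(s)|\leq e^{-\gamma s}$ on $[s_0,s_1]$. Then $\|z(s)\|_{m+2}\leq Ce^{-\gamma s}$ on this interval. Moreover $\frac d{ds}(e^{2\gamma s}|\Pi z|^2)>0$ at each of its points where $|\Pi z|=e^{-\gamma s}$.
\end{lemma}

\begin{proof}
We argue on the maximal subinterval, starting at $s_0$, on which
\begin{equation}\label{weak}
\|z\|_{m+2}\leq\nu^{3/5}.
\end{equation}
There, \eqref{N} and Lemma \ref{lemout} give
\begin{equation}\label{low}
\|z_s-\mathcal Lz\|_m\leq C(\nu^{8/5}+\nu^{6/5}+\nu)\leq Ce^{-\kappa s}.
\end{equation}
By Duhamel's formula, Proposition \ref{propsg}(i) and $\gamma<\kappa$, we get $\|(1-\Pi)z\|_m\leq Ce^{-\gamma s}$. Hence $\|z\|_m\leq Ce^{-\gamma s}$.

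Let $E=(z,z)_{m+2}$ and $D=\|\nabla z\|_{m+2}$. Lemma \ref{lemen}, \eqref{N} and \eqref{zeq} give
\[\tfrac12E_s\leq-\tfrac45\kappa E+Ce^{-2\gamma s}-C^{-1}\nu D^2+C\nu E+CE(E^{1/2}+D)+C\nu E^{1/2}(1+D).\]
Young's inequality absorbs the terms that are linear in $D$, at the cost of $C(\nu^{-1}E+\nu)E$. By \eqref{weak}, $\nu^{-1}E\leq C\nu^{1/5}$. For small $T$ we therefore have
\[E_s\leq-\tfrac32\kappa E+Ce^{-2\gamma s}.\]
Since $2\gamma<\frac32\kappa$ and $E(s_0)\leq Ce^{-2\gamma s_0}$, it follows that $E\leq Ce^{-2\gamma s}$. As $\gamma>\frac35\kappa$, this strictly improves \eqref{weak} for small $T$. So the subinterval is all of $[s_0,s_1]$.

Finally, where $|\Pi z|=e^{-\gamma s}$, Proposition \ref{propsg}(ii) and \eqref{low} give
\[\tfrac12\tfrac d{ds}\big(e^{2\gamma s}|\Pi z|^2\big)\geq\gamma-\gamma_1-Ce^{-(\kappa-\gamma)s}>0.\qedhere\]
\end{proof}

\subsection{Existence of blow-up solutions}
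We can now state the main results. In the statements, we return to the unknowns of \eqref{sys} and write the radial profiles as functions of the radius.

\begin{theorem}\label{thmA}
Let $\alpha=0$ and $b_1=0$. Let $D_1,D_2,\chi,\tau,b_2>0$, $c_1,c_2\geq0$ and $a_1,a_2\in\R$ be arbitrary. Let $N\geq7$, and let $\Omega$ and $\Gamma$ satisfy $(G_7)$. There is a sequence of exponents $\beta<\frac12$, decreasing to $\frac{1+\sqrt{10}}9$, for each of which the following holds.

For every $\varepsilon>0$ there are $T\in(0,\varepsilon)$ and positive $u_0,v_0\in C^\infty(\bar\Omega)$, constant near $\partial\Omega$ and with $\int_\Omega u_0<\varepsilon$, such that the classical solution of \eqref{sys} exists on $[0,T)$ and blows up at time $T$. More precisely, with $\mu=2-2\beta$,
\begin{equation}\label{conv}
(T-t)^\mu u-U\Big(\frac{\operatorname{dist}(x,\Gamma)}{(T-t)^\beta}\Big)\to0,\qquad(T-t)^{1-2\beta}v-V\Big(\frac{\operatorname{dist}(x,\Gamma)}{(T-t)^\beta}\Big)\to0
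\end{equation}
uniformly in $\bar\Omega$ as $t\to T$, where $U$ and $V$ are smooth, positive and decay at infinity. The solution stays bounded on compact subsets of $\bar\Omega\setminus\Gamma$.

In particular, the Neumann problem for \eqref{rep} has solutions that blow up in finite time in every smooth bounded domain of $\R^7$ and in every ball of $\R^N$, $N\geq7$.
\end{theorem}

\begin{theorem}\label{thmB}
There is a finite set $\mathcal E$, independent of all parameters, with the following property. Let $\alpha=1$, $D_1,D_2,\chi,\tau,b_2>0$, $c_1,c_2\geq0$ and $a_1,a_2\in\R$, and suppose that
\[b=\frac{\tau b_1}{b_2}\in\Big[0,\frac14\Big)\setminus\mathcal E.\]
Let $N\geq5$, and let $\Omega$ and $\Gamma$ satisfy $(G_5)$. Then the second paragraph of Theorem \ref{thmA} holds with $\mu=1$, for a sequence of exponents $\beta<\frac12$ decreasing to the positive root of $10\beta^2=(1+b)(1+2\beta)$.
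\end{theorem}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
It suffices to treat \eqref{nsys}, since the normalization only multiplies the unknowns and the profiles by constants. We take a profile from Proposition \ref{propI} or \ref{propII}, and the data \eqref{data}. For $|\mathbf e|\leq1$, let $s^*(\mathbf e)$ be the supremum of those $s_1$ for which the hypothesis of Lemma \ref{lemboot} holds. We claim that $s^*(\mathbf e)=\infty$ for some $\mathbf e$.

If $s^*(\mathbf e)<\infty$, then Lemmas \ref{lemout} and \ref{lemboot}, together with \eqref{pt}, bound $\|u\|_{L^\infty}+\|v\|_{W^{1,\infty}}$ up to the corresponding time. So the solution continues past $s^*$, and $e^{\gamma s^*}|\Pi z(s^*)|=1$. This already proves the claim if $\mathcal Y=\{0\}$.

Otherwise, suppose that $s^*$ is finite for all $\mathbf e$. By Lemma \ref{lemboot}, the function $e^{\gamma s}|\Pi z(s)|$ is less than $1$ before $s^*$ and crosses $1$ transversally at $s^*$. Hence $s^*$ is continuous in $\mathbf e$, and $s^*=s_0$ when $|\mathbf e|=1$. The map $\mathbf e\mapsto e^{\gamma s^*}\Pi z(s^*)$ is then a continuous retraction of the unit ball of $\mathcal Y$ onto its boundary. This contradicts Brouwer's theorem, and the claim follows.

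For this $\mathbf e$, the solution exists on $[0,T)$ and $\|z(s)\|_{m+2}\leq Ce^{-\gamma s}$. Since $\jy^\eta U$ and $\jy^\eta V$ are bounded, \eqref{pt} gives \eqref{conv} on $|X|\leq3\ell$. On $|X|\geq2\ell$ the solution is bounded by Lemma \ref{lemout}, and the profiles tend to zero. So \eqref{conv} holds there too. In particular, $u$ and $v$ tend to infinity on $\Gamma$.

For each $\ell'\in(0,\ell)$, the bound \eqref{ann} now holds on all of $\{|X|\geq\ell'\}$, with a constant that depends on $\ell'$. Repeat the first estimate in \eqref{duh} with $\ell'$ in place of $\ell$. The term $M^2$ is no longer needed, so the solution is bounded on $|X|\geq2\ell'$.

Finally, $u_0\leq C|X|^{-\mu r}\zeta_1+\ell$ with $\mu r<n$, where $C$ depends only on the profile. Choosing first $\ell$ and then $T$ small gives $\int_\Omega u_0<\varepsilon$ and $T<\varepsilon$.
\end{proof}

\section{Conclusion and discussion}\label{s6}
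We have shown that a population can concentrate in finite time while fleeing from a quantity whose growth it sustains. The delay in the response of $v$ is essential. In the parabolic-elliptic version of \eqref{rep}, the term $u\Delta v=uv-u^2$ acts as damping. In the fully parabolic system, the same feedback acts as a restoring force and carries waves, which can focus. For \eqref{rep}, the density then grows like $(T-t)^{-(2-2\beta)}$, faster than the rate $(T-t)^{-1}$ suggested by parabolic scaling. This is consistent with the Lyapunov functional, because the singularity $|X|^{2-2r}$ of $\bar u$ and $|\nabla\bar v|^2$ is well within the integrable range.

Several questions remain. The most important is global regularity for \eqref{rep} in dimensions $3\leq N\leq6$, which we do not decide. In dimension $n$, the saddle-node of case (I) occurs at $\beta_*=1/(\sqrt{n+3}-1)$, and $\beta_*<\frac12$ exactly when $n>6$. So our construction cannot reach lower dimensions, and $n=6$ is its borderline case. For the Lotka--Volterra system, dimensions three and four are likewise not covered. We also do not know whether the set $\mathcal E$ is empty.

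Our initial data are found by adjusting finitely many parameters, and we make no claim that the blow-up is stable. It would be interesting to know whether an open set of data blows up, perhaps through a converging front. Finally, the construction uses that $u$ promotes the growth of $v$. Whether mutual avoidance in \eqref{gen}, with competitive kinetics, can produce unbounded solutions is a separate problem.

\end{document}
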